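# Predictive online optimisation and the adaptive complexity of submodular maximisation

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many parallel rounds of value queries does it take to maximise a monotone submodular function, under a cardinality constraint, to within the factor $1-1/e-\varepsilon$? Up to logarithmic factors, earlier work places the answer between $\varepsilon^{-1/3}$ and $\varepsilon^{-2}$. We show that it is $\varepsilon^{-1/2}$, improving both bounds. For the upper bound we view the greedy process as a dynamic problem, which we track with one predicted proximal step per time frame. On $n$ elements this takes $O(\varepsilon^{-1/2}\log^{3/2}n)$ rounds. For the lower bound we conceal a matching problem on a path by total variation regularisation. This forces $\Omega(\varepsilon^{-1/2})$ rounds for all $\varepsilon\ge n^{-1/6}$.

## 1 Introduction

On a ground set $E$ of $n\ge2$ elements, with a budget $b\in\{1,\dots,n\}$, consider the problem

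$$\mathrm{OPT}:=\max\{f(S)\mid S\subset E,\ \#S\le b\},\tag{1.1}$$

where $f$ is monotone and submodular, $f(\emptyset)=0$, and we can only query values of $f$. The greedy method attains $(1-1/e)\mathrm{OPT}$ [18], and polynomially many queries cannot guarantee a better constant [17]. However, the method is sequential. Balkanski and Singer [3] therefore introduced *adaptive complexity*. An algorithm works in *rounds*, each consisting of polynomially many queries that depend only on the answers of earlier rounds, and we count the rounds.

The factor $1-1/e-\varepsilon$ can be reached in $O(\varepsilon^{-2}\log n)$ rounds [2, 6, 11, 12]; see [7] for a later, more practical method. We are not aware of a better dependence on $\varepsilon$. In the other direction, $\Omega(\log n/\log\log n)$ rounds are needed for any constant factor [3]. Moreover, Li, Liu, and Vondrák [15] proved that $r\le n^c$ rounds cannot give a factor above

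$$1-1/e-\Omega\bigl(\min\{r^{-1},\,r^{-3}\log^2n\}\bigr).$$

The number of rounds is thus polynomial in $1/\varepsilon$, with an exponent between $1/3$ and $2$. Our goal is to determine this exponent. For the related packing and covering linear programs, a similar $\varepsilon^{-2}$ barrier was recently lowered to $\varepsilon^{-1}$ [10].

Threshold methods [1] buy the elements whose marginal gain exceeds a slowly falling price. Their parallel versions typically pass through $1/\varepsilon$ prices, and solve the problem at each price afresh, to accuracy $\varepsilon$. Yet consecutive problems are closely related. For sequences of convex problems in dynamic imaging, Valkonen [22] showed how to exploit such a relationship. One carries the iterate from frame to frame and takes a single proximal step in each. The step is preceded by a primal and a dual *prediction*, the latter itself proximal and designed to make a regret estimate hold. No individual frame is solved accurately.

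Our method for (1.1) has a similar outline, and we borrow this terminology. The frames are price levels, the carried iterate is the *velocity* at which we buy elements, and the vector of marginal gains acts as the dual variable. Since the problem is not convex, we need our own regret estimates.

### Main contributions

**Theorem 1.1.**

(a) *For every $\varepsilon\in(0,1)$, a randomised algorithm finds a feasible $S$ with $\mathbb Ef(S)\ge(1-1/e-\varepsilon)\mathrm{OPT}$ in*
$$O\bigl(\min\{\varepsilon^{-1}\log n,\ \varepsilon^{-1/2}\log^{3/2}n\}\bigr)$$
*rounds. It uses $\operatorname{poly}(n,1/\varepsilon)$ queries and real arithmetic operations, including $\exp$ and $\log$.*

(b) *Let $n$ be large enough and $1\le r\le n^{1/12}$. For every randomised algorithm that uses $r$ rounds and at most $\exp(n^{1/7})$ queries, there is an instance of (1.1) on which its output satisfies*
$$\mathbb Ef(S)\le\Bigl(1-\frac1e-\frac1{400(r+2)^2}\Bigr)\mathrm{OPT}.$$

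Hence, for $\varepsilon\ge n^{-1/6}$, the adaptive complexity is $\varepsilon^{-1/2}$ up to a factor $O(\log^{3/2}n)$.

In Section 2 we construct the primal predictor, which alone gives the first bound of (a). In Section 3 we add the dual predictor and the proximal step to obtain the second. We apply these results to set functions in Section 4, and prove (b) in Section 5.

### Notation

Inequalities, products, $\exp$, and $\log$ act on vectors componentwise. We write $|x|$ for the $1$-norm, $\mathbf 1$ for the vector of ones, $\mathbf 1_A$ for the indicator vector of $A$, and $\mathbf 1_j$ for a unit vector. A map $w$ is *antitone* if $x\le x'$ implies $w(x)\ge w(x')$. A *ray* is a map $s\mapsto x+su$, $s\ge0$, with $x,u\ge0$. The Kullback–Leibler divergence is
$$D(x,v):=\langle x,\log(x/v)\rangle-|x|+|v|.$$

A function $Q$ has *increasing differences* if
$$Q(x+d+d')-Q(x+d')\ge Q(x+d)-Q(x)\qquad(d,d'\ge0).$$
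By telescoping, it suffices to verify this for $d$ and $d'$ along coordinate axes.

## 2 Predictive online thresholding

As in the continuous greedy method [4], we work with fractional solutions. We normalise both the budget and the target value to one.

**Assumption 2.1.**

1. $F:\mathbb R^n_+\to\mathbb R$ is continuously differentiable, $F(0)=0$, and $\nabla F$ is non-negative and antitone.
2. An unknown *comparison point* $\bar x\ge0$ with $|\bar x|=1$ satisfies
$$\langle\nabla F(x),\bar x\rangle\ge1-F(x)\qquad(x\ge0).\tag{2.1}$$
3. The *frame length* $h\in(0,1/10]$ is such that $N:=3/h$ is an integer. We set $t_k:=kh$, $\theta_k:=(1+3h)e^{-t_k}$, and $\delta:=e^{-3}h^3$.
4. We have an antitone map $w:\mathbb R^n_+\to\mathbb R^n_+$, right-continuous on rays, with $w_i(x)\le\delta$ whenever $x_i$ is large enough. One round reveals $w$ on one ray.
5. $\nabla F\le w\le\nabla F+\delta\mathbf 1$.

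We do not assume any Lipschitz bound on $\nabla F$. By item 1, $F$ is concave on rays, and $-F$ has increasing differences.

We measure progress at time $t$ by

$$U_t(x):=e^t(1-F(x))+|x|-1-t.$$

The weight $e^t$ plays the role of the testing parameters of [22]; compare also the distorted objective of [13]. We have $U_0(0)=0$. Since $te^{-t}\le1/e$, also

$$1-F(x)\le 1/e+e^{-t}\bigl(U_t(x)+1-|x|\bigr).\tag{2.2}$$

It is therefore enough to keep $U_t$ small until the budget is spent.

The primal predictor returns a point $\xi$ that we buy, and a larger point $z$ at which we evaluate marginal gains. A threshold routine with two nested outputs was used in [8] to treat non-monotone functions.

**Algorithm 2.1 (Primal predictor).** Given $x\ge0$ and $\theta>\delta$, set $\xi:=z:=x$. While $A:=\{i\mid w_i(z)>\theta\}$ is non-empty:

1. For $i\in A$, find $s_i:=\min\{s\ge0\mid w_i(z+s\mathbf 1_A)\le\theta\}$.
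2. Let $\bar s$ be the $\lceil\#A/2\rceil$-th smallest of the $s_i$.
3. Update $z:=z+\bar s\mathbf 1_A$ and $\xi:=\xi+\sum_{i\in A}\min\{\bar s,s_i\}\mathbf 1_i$.

**Lemma 2.2.** *Under Assumption 2.1, Algorithm 2.1 stops in $O(\log n)$ rounds with $x\le\xi\le z$ and $w(z)\le\theta\mathbf 1$. Moreover,*
$$F(\xi)-F(x)\ge(\theta-\delta)|\xi-x|\quad\text{and}\quad F(z)-F(\xi)\le\theta|\xi-x|.\tag{2.3}$$

*Proof.* Each pass takes one round and, as $w$ is antitone, at least halves $A$.

Within a pass, let $z(s):=z+s\mathbf 1_A$ and $\xi(s):=\xi+\sum_{i\in A}\min\{s,s_i\}\mathbf 1_i\le z(s)$. Define
$$\mu:=|\xi(\bar s)-\xi|\quad\text{and}\quad I:=\sum_{i\in A}\int_0^{\min\{\bar s,s_i\}}\partial_iF(z(s))\,ds.$$
Since $\nabla F$ is antitone, and $w_i(z(s))>\theta$ for $s<s_i$,
$$F(\xi(\bar s))-F(\xi)\ge I\ge(\theta-\delta)\mu.$$

At least half of the $s_i$ are at least $\bar s$, so $\sum_{i\in A}(\bar s-s_i)_+\le\mu$. As $\partial_iF(z(s))\le\theta$ for $s\ge s_i$, it follows that
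$$F(z(\bar s))-F(z)\le I+\theta\mu\le F(\xi(\bar s))-F(\xi)+\theta\mu.$$
Summing the last two displays over the passes gives (2.3). ∎

In frame $k\in\{0,\dots,N-1\}$ we apply the predictor to $(x^k,\theta_k)$, and call the result $(\xi^k,z^k)$. We then move from $\xi^k$ with some velocity for time $h$. The predicted gains at velocity $u\ge0$, net of the price, are

$$g_k(u):=\frac1h\int_0^he^{t_k+s}\,w(z^k+su)\,ds-\mathbf 1.$$

The map $g_k$ is antitone and takes one round to evaluate. Since $w(z^k)\le\theta_k\mathbf 1$ and $(1+3h)e^h\le1+5h$,

$$g_k(u)\le5h\mathbf 1.\tag{2.4}$$

The next estimate allows us to predict with a velocity $u$, but move with a smaller velocity $v$.

**Lemma 2.3.** *Under Assumption 2.1, $U_{t_k}(\xi^k)\le U_{t_k}(x^k)$. For all $0\le v\le u$,*
$$U_{t_{k+1}}(\xi^k+hv)\le U_{t_k}(x^k)+h\langle g_k(u),\bar x\rangle-h\langle g_k(v),v\rangle+h^2|u-v|+h^4|v|.\tag{2.5}$$

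*Proof.* We drop the index $k$ and write $\mu:=|\xi-x|$. For $s\in[0,h]$ we have $e^{t+s}\delta\le h^3$ and $e^{t+s}\theta\le2$. By (2.3),
$$U_t(\xi)-U_t(x)\le-(3h-h^3)\mu\le-2h\mu.\tag{2.6}$$

Next we differentiate:
$$\frac d{ds}U_{t+s}(\xi+sv)=\bigl[e^{t+s}(1-F(\xi+sv))-1\bigr]-\langle e^{t+s}\nabla F(\xi+sv)-\mathbf 1,v\rangle.$$

To bound the bracket, observe that $\nabla F\le\theta\mathbf 1$ above $z$, and that $F(z+sv)-F(\xi+sv)\le F(z)-F(\xi)$. With (2.3) this yields
$$F(z+su)-F(\xi+sv)\le\theta(\mu+s|u-v|).$$
Applying (2.1) at $z+su$, we see that the bracket is at most
$$\langle e^{t+s}w(z+su)-\mathbf 1,\bar x\rangle+2\mu+2s|u-v|.$$

In the inner product we use $\nabla F(\xi+sv)\ge w(z+sv)-\delta\mathbf 1$. Integrating over $[0,h]$ and adding (2.6) gives (2.5). ∎

Both of our methods start from $x^0=0$ and iterate

$$x^{k+1}:=\xi^k+hv^{k+1}\tag{2.7}$$

with velocities $v^{k+1}\ge0$. They share a *stopping rule*. As soon as $|x^{k+1}|>1$, we output the point $\hat x$ with $|\hat x|=1$ on the polygonal path from $x^k$ through $\xi^k$ to $x^{k+1}$. If this never happens, we output $\hat x:=x^N$.

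**Lemma 2.4.** *Let Assumption 2.1 hold and $\Delta\ge0$. If all generated iterates satisfy $U_{t_k}(x^k)+4h^2|v^k|\le\Delta$, then $F(\hat x)\ge1-1/e-\Delta$.*

*Proof.* If $\hat x=x^N$, then $1-F(\hat x)\le e^{-3}(4+\Delta)\le1/e+\Delta$.

If $\hat x\in[x^k,\xi^k]$ with $|\hat x|=1$, then $U_{t_k}(\hat x)\le\Delta$ by Lemma 2.3 and convexity on this segment. The claim follows from (2.2).

Otherwise $\hat x=(1-\lambda)\xi^k+\lambda x^{k+1}$ for some $\lambda\in[0,1]$. With $\mu:=h|v^{k+1}|$, we have $|\xi^k|=1-\lambda\mu$ and $|x^{k+1}|=1+(1-\lambda)\mu$. Thus (2.2) gives
$$\begin{aligned}1-F(\xi^k)&\le1/e+\Delta+e^{-t_k}\lambda\mu,\\1-F(x^{k+1})&\le1/e+\Delta-e^{-t_{k+1}}(1-\lambda+4h)\mu.\end{aligned}$$
By concavity on rays,
$$1-F(\hat x)\le1/e+\Delta+\lambda\mu e^{-t_{k+1}}\bigl[(1-\lambda)(e^h-1)-4h\bigr].$$
The last bracket is negative. ∎

**Theorem 2.5.** *Under Assumption 2.1, the iteration (2.7) with $v^k\equiv0$ takes $O(h^{-1}\log n)$ rounds, and $F(\hat x)\ge1-1/e-15h$.*

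*Proof.* With $u=v=0$, (2.4) and (2.5) give $U_{t_k}(x^k)\le5kh^2\le15h$. We finish with Lemmas 2.2 and 2.4. ∎

## 3 A predictive online proximal greedy method

We now use the velocity to reduce the error from order $h$ to order $h^2$.

### 3.1 The algorithm and the dual predictor

The inner products in (2.5) form a regret of the velocities against $\bar x$. We control it with the entropic proximal step

$$T_k(u):=\operatorname*{arg\,max}_{v\ge0}\ \langle g_k(u),v\rangle-8hD(v,v^k)=v^k\exp\Bigl(\frac{g_k(u)}{8h}\Bigr).$$

Learning the increments of a path online, from gradients averaged over segments, appears in [9]. The resulting second-order dynamics resemble accelerated mirror descent [14].

Ideally we would take $v^{k+1}$ as a fixed point of $T_k$. In the conceptual prox-method [19], such a point is found by contraction. Our $T_k$ need not be a contraction, but it is antitone, and this will be enough.

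**Algorithm 3.1 (Predictive online proximal greedy method).** Set $x^0:=0$ and $v^0:=\mathbf 1/n$. For $k=0,\dots,N-1$, subject to the stopping rule:

1. *Primal prediction.* Compute $(\xi^k,z^k)$ from $(x^k,\theta_k)$ by Algorithm 2.1.
2. *Dual prediction.* Iterate $p^{j+1}:=T_k(p^j)$ from $p^0:=2v^k$, writing $d_j:=|p^{j+1}-p^j|$. Set $u^k:=p^j$ for the first even $j$ with $d_j\le2d_{j+1}+h$.
3. *Proximal step.* Set $v^{k+1}:=T_k(u^k)$ and $x^{k+1}:=\xi^k+hv^{k+1}$.

**Lemma 3.1.** *Under Assumption 2.1, the dual prediction takes $O(\log(1/h))$ rounds. We have $v^{k+1}\le u^k$, $|v^{k+1}|\le2/h$, and the prediction bound*
$$|v^{k+1}|-|v^k|+\frac14|u^k-v^{k+1}|\le\frac1{8h}\langle g_k(v^{k+1}),v^{k+1}\rangle+\frac h4.\tag{3.1}$$

*Proof.* If frame $k$ is executed, then $|v^k|\le1/h$. This is clear for $k=0$, and otherwise follows from $hv^k\le x^k$ and $|x^k|\le1$.

By (2.4) and $e^{5/8}<2$, every value of $T_k$ is at most $2v^k$. In particular, $|v^{k+1}|\le2/h$ and $p^1,p^2\le p^0$. Repeatedly applying the antitone map $T_k$ to the last two inequalities gives
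$$p^1\le p^3\le\dots\le p^4\le p^2\le p^0.$$
Hence $d_j$ is non-increasing, and $v^{k+1}\le u^k$. If the test fails at $j$, then $d_j>h$ and $d_{j+2}\le d_{j+1}<d_j/2$. As $d_0\le2/h$, the test fails $O(\log(1/h))$ times.

For scalars $0\le a\le a'\le2c$ with $a'>0$,
$$a\log(a'/c)-a+c\ge(a'-a)/2.$$
Indeed, both sides are affine in $a$, and the inequality holds at $a=0$ and at $a=a'$.

For the accepted $j$, we take $a=p^{j+1}_i=v^{k+1}_i$, $a'=p^{j+2}_i=T_k(v^{k+1})_i$, and $c=v^k_i$. Summing over $i$,
$$\frac1{8h}\langle g_k(v^{k+1}),v^{k+1}\rangle-|v^{k+1}|+|v^k|\ge\frac{d_{j+1}}2\ge\frac{d_j-h}4.$$
Since $d_j=|u^k-v^{k+1}|$, this is (3.1). ∎

**Remark 3.2 (Interpretation of the dual predictor).** If the inner iteration contracts, the prediction soon becomes accurate. If it stalls, then either the gains at $v^{k+1}$ are well above the predicted ones, or the proximal step is long. In both cases the regret estimate has a surplus that pays for the prediction error. This is why we need no smoothness.

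### 3.2 A general regret estimate

**Theorem 3.3.** *Under Assumption 2.1, all iterates generated by Algorithm 3.1 satisfy*
$$U_{t_k}(x^k)+8h^2D(\bar x,v^k)\le8h^2\log n+4kh^3.$$

*Proof.* By the definition of the proximal step,
$$D(\bar x,v^{k+1})-D(\bar x,v^k)=|v^{k+1}|-|v^k|-\frac1{8h}\langle g_k(u^k),\bar x\rangle.$$
We insert (3.1) and multiply by $8h^2$ to get
$$\begin{aligned}8h^2\bigl[D(\bar x,v^{k+1})-D(\bar x,v^k)\bigr]\le{}&h\langle g_k(v^{k+1}),v^{k+1}\rangle-h\langle g_k(u^k),\bar x\rangle\\&-2h^2|u^k-v^{k+1}|+2h^3.\end{aligned}$$

Now we add (2.5) with $u=u^k$ and $v=v^{k+1}$. The inner products cancel, and $|u^k-v^{k+1}|$ is left with a negative coefficient. Thus $U_{t_k}(x^k)+8h^2D(\bar x,v^k)$ grows by at most $2h^3+h^4|v^{k+1}|\le4h^3$ per frame. Initially, $U_0(0)=0$ and $D(\bar x,v^0)\le\log n$. ∎

**Corollary 3.4.** *Under Assumption 2.1, Algorithm 3.1 takes $O(h^{-1}\log(n/h))$ rounds, and*
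$$F(\hat x)\ge1-1/e-h^2\bigl(8\log(2n)+12\bigr).$$

*Proof.* The inequality $D(\bar x,v/2)\ge0$ rearranges as $D(\bar x,v)\ge|v|/2-\log2$. Since $kh\le3$, Theorem 3.3 verifies the hypothesis of Lemma 2.4 with $\Delta=h^2(8\log(2n)+12)$. Lemmas 2.2 and 3.1 count the rounds. ∎

**Remark 3.5.** The round counts of both methods, and the bound $|\hat x|\le1$, only use items 3 and 4 of Assumption 2.1.

## 4 Submodular set functions

We now return to (1.1). For $x\in\mathbb R^E_+$, let the random set $R(x)$ contain each $i$ independently with probability $1-e^{-bx_i}$. Define $F(x):=\mathbb Ef(R(x))$.

**Lemma 4.1.** *If $\mathrm{OPT}\ge1$, then $F$ satisfies items 1 and 2 of Assumption 2.1. Moreover, from any $x\ge0$ with $|x|\le1$ we can draw, without queries, a set $S$ with $\#S\le b$ and $\mathbb Ef(S)\ge F(x)$.*

*Proof.* Differentiation gives
$$\partial_iF(x)=b\,\mathbb E\bigl[f(R(x)\cup\{i\})-f(R(x))\bigr].\tag{4.1}$$
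This is non-negative and antitone by monotonicity and submodularity. For an optimal set $O$ of size $b$, take $\bar x:=\mathbf 1_O/b$. Then
$$\langle\nabla F(x),\bar x\rangle\ge\mathbb E[f(R(x)\cup O)-f(R(x))]\ge\mathrm{OPT}-F(x).$$

For the rounding, consider independent draws that give $i$ with probability $x_i$, and nothing with probability $1-|x|$. Let $a_m$ be the expected value of $f$ on the set formed by $m$ draws. By submodularity, $m\mapsto a_m$ is concave. A Poisson number of draws with mean $b$ gives a set distributed as $R(x)$. Hence $F(x)\le a_b$ by Jensen's inequality, and we form $S$ from $b$ draws. ∎

We prove the following sampling lemma in Appendix A.

**Lemma 4.2.** *Suppose $f(\{i\})\le1$ for all $i$, and let $\delta,\varepsilon\in(0,1)$. There is a random map $w$ that always satisfies item 4 of Assumption 2.1, with $\operatorname{poly}(n,1/\delta,1/\varepsilon)$ queries per ray. It is a step function on each ray, and satisfies item 5 with probability at least $1-\varepsilon/3$.*

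*Proof of Theorem 1.1(a).* If $\varepsilon<n^{-2}$, the greedy method takes $b\le\varepsilon^{-1/2}$ rounds. So let $\varepsilon\ge n^{-2}$.

One round finds $f_*:=\max_if(\{i\})$, which we may assume positive. We have $f_*\le\mathrm{OPT}\le bf_*$. Hence one of the guesses $\Gamma=(1+\varepsilon/3)^jf_*\le bf_*$, $j\ge0$, satisfies
$$\Gamma\le\mathrm{OPT}\le(1+\varepsilon/3)\Gamma.\tag{4.2}$$
We run either of our methods on $f/\Gamma$ for all the guesses in parallel. We round each output by Lemma 4.1, and select the best set in one more round.

With $h=\Theta(\varepsilon)$ in Theorem 2.5, or $h=\Theta(\sqrt{\varepsilon/\log n})$ in Corollary 3.4, the error term is at most $\varepsilon/3$. The guess (4.2) therefore ensures
$$\mathbb Ef(S)\ge(1-\varepsilon/3)(1-1/e-\varepsilon/3)\Gamma\ge(1-1/e-\varepsilon)\mathrm{OPT}.$$
By Remark 3.5, all the runs finish in $O(\varepsilon^{-1}\log n)$ or $O(\varepsilon^{-1/2}\log^{3/2}n)$ rounds, respectively. As $w$ is a step function on rays, the $s_i$ and $g_k$ take polynomially many operations to compute. ∎

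## 5 A lower bound

We hide a random partition of $E$, of which each round exposes only one new part, as in [3, 5, 15]. Within the parts we plant a good solution, in the manner of [16].

Our parts are the edges of a path, whose vertices have to be covered evenly. As with Nesterov's tridiagonal function [20], an algorithm that has seen only $r$ edges suffers an error of order $r^{-2}$. The difficulty is to keep the other edges *exactly* invisible. For this we use the tendency of total variation regularisation to produce flat solutions.

Throughout the section,
$$L:=2r+4,\quad\alpha:=\frac1{4000L^2},\quad M:=2\log\frac1\alpha+1,\quad\beta:=\frac\alpha{4M},\quad\rho:=\frac\alpha{4L}.$$

### 5.1 A regularised coverage function

Let $q(s):=(e^{-s/2}-\alpha)_+^2$ for $s\in\mathbb R$. This function is convex, non-increasing, and continuously differentiable. It vanishes on $[M-1,\infty)$ and satisfies $q\le|q'|$. For *loads* $\ell\in\mathbb R^L$, define the infimal convolution

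$$Q(\ell):=\min\Bigl\{\frac1L\sum_{j=1}^Lq(\ell_j+y_j-y_{j-1})\Bigm|y_0=y_L=0,\ |y_j|\le\alpha\Bigr\}.\tag{5.1}$$

Clearly $Q$ is convex and non-increasing, and does not depend on $\ell_j$ as long as $\ell_j\ge M$. Jensen's inequality gives $Q(0)=(1-\alpha)^2$. Since $q(s+2\alpha)\ge e^{-s}-4\alpha$ for $s\ge0$,

$$\frac1L\sum_je^{-\ell_j}-4\alpha\le Q(\ell)\le\frac1L\sum_jq(\ell_j)\qquad(\ell\ge0).\tag{5.2}$$

**Lemma 5.1.**

1. *$Q$ has increasing differences.*
2. *$Q$ is differentiable, and $Q(\ell)-Q(\ell+s\mathbf 1_j)\le(1+4\alpha)|\partial_jQ(\ell)|$ for all $s\ge0$.*
3. *Let $1\le t<L$. Suppose $\ell$ and $\ell'$ have the same sum and the same first $t$ entries. If all their other entries lie in one interval of length $\alpha/L$, then $Q(\ell)=Q(\ell')$.*

*Proof.* (1) With $q^*$ the Fenchel conjugate, the minimax theorem on the compact set of $y$ gives
$$LQ(\ell)=\sup_p\Psi(p,\ell),\qquad\Psi(p,\ell):=\langle p,\ell\rangle-\sum_jq^*(p_j)-\alpha\sum_{j<L}|p_j-p_{j+1}|.$$
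Each term is supermodular in $(p,\ell)$. That is, for the componentwise maximum $\vee$ and minimum $\wedge$,
$$\Psi(p,\ell)+\Psi(p',\ell')\le\Psi(p\vee p',\ell\vee\ell')+\Psi(p\wedge p',\ell\wedge\ell').$$
Taking suprema, as in [21], shows that $Q$ is supermodular. This gives increasing differences along distinct axes. Along a single axis they follow from convexity.

(2) Let $y$ be optimal at $\ell$, and set $\lambda_j:=\ell_j+y_j-y_{j-1}$. Fixing $y$ in (5.1) gives a differentiable majorant of the convex function $Q$, exact at $\ell$. Hence $Q$ is differentiable, and $\partial_jQ(\ell)=q'(\lambda_j)/L$, where $|\lambda_j-\ell_j|\le2\alpha$.

For $0\le s\le4\alpha$, convexity gives $|\partial_jQ(\ell+s\mathbf 1_j)|\le|\partial_jQ(\ell)|$. For $s\ge4\alpha$, the formula for the derivative gives
$$|\partial_jQ(\ell+s\mathbf 1_j)|\le|q'(\lambda_j+s-4\alpha)|/L.$$
The integral over $s\ge0$ is thus at most $4\alpha|\partial_jQ(\ell)|+q(\lambda_j)/L$. We conclude by $q\le|q'|$.

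(3) Let $m:=L-t$, and let $\bar\ell$ be the common mean of the last $m$ entries. Take $y$ optimal at $\ell$. By Jensen's inequality, the last $m$ terms of the sum in (5.1) total at least $mq(\bar\ell-y_t/m)$.

Define $y'_j:=y_j$ for $j\le t$, and
$$y'_{t+i}:=(1-i/m)y_t-\sum_{j=t+1}^{t+i}(\ell'_j-\bar\ell)\qquad(i=1,\dots,m).$$
Then $y'_L=0$ and $|y'_{t+i}|\le(1-i/m)\alpha+i\alpha/L\le\alpha$. Moreover, $\ell'_j+y'_j-y'_{j-1}=\bar\ell-y_t/m$ for all $j>t$. Thus $Q(\ell')\le Q(\ell)$. The reverse inequality holds by symmetry. ∎

### 5.2 The random instance

Define $\omega$ by $1/\omega:=\lfloor n\beta/(2L)\rfloor$, and take the budget $b:=L/(2\omega)$. For large $n$ and $r\le n^{1/12}$, this is an integer in $[1,n]$.

We place each element independently in one of the parts $X_1,\dots,X_L$. Each $X_j$ with $j<L$ has probability $2/(2L-1)$, and $X_L$ has probability $1/(2L-1)$. Independently, we *mark* each element with probability $\beta$.

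For $S\subset E$, let
$$m_0:=0,\qquad m_j:=\omega\,\#(S\cap X_j)\quad(1\le j<L),\qquad m_L:=2\omega\,\#(S\cap X_L),$$
and define the loads $\ell_j:=m_{j-1}+m_j$. Thus $X_j$ acts as the edge $\{j,j+1\}$, and $X_L$ as a loop at $L$. The loads sum to $2\omega\,\#S$.

The odd edges form a perfect matching. For odd $j$, let $o_j=o_{j+1}$ be $\omega$ times the number of marked elements in $S\cap X_j$. Set $a:=\ell-o$. Both $a$ and $o$ are linear in $\mathbf 1_S$ with non-negative coefficients.

With $\zeta_1,\dots,\zeta_L$ independent and uniform on $[0,1]$, define
$$Z_j(s):=\min\{s,\alpha\}+\begin{cases}M,&(1+4\alpha)\zeta_j<s-\alpha,\\0,&\text{otherwise},\end{cases}$$
and
$$H(a,o):=\mathbb E_\zeta\,Q\bigl((a_j+Z_j(o_j))_{j=1}^L\bigr),\qquad f(S):=Q(0)-H(a,o).$$

**Lemma 5.2.** *The function $f$ is monotone and submodular, with $f(\emptyset)=0$. With probability at least $1-Le^{-1/(4\omega)}$, we have $\mathrm{OPT}\ge1-7\alpha$.*

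*Proof.* Each $Z_j$ is non-decreasing with $Z_j(0)=0$. Hence $f$ is monotone and $f(\emptyset)=0$.

For submodularity, we show that $H$ has increasing differences. For every pair of axes other than $(o_j,o_j)$, this holds for each fixed $\zeta$ by Lemma 5.1(1). It remains to prove convexity in $o_j$.

Fix $\zeta_i$ for $i\ne j$, and let $\tilde\ell$ be the argument of $Q$ when $o_j=\alpha$. As a function of $o_j$, the expectation over $\zeta_j$ is continuous and has three pieces:

- On $[0,\alpha]$ it is convex, with final slope $\partial_jQ(\tilde\ell)$.
- On $[\alpha,1+5\alpha]$ it is affine, with slope $[Q(\tilde\ell+M\mathbf 1_j)-Q(\tilde\ell)]/(1+4\alpha)$.
- After this it is constant.

By Lemma 5.1(2), the middle slope lies in $[\partial_jQ(\tilde\ell),0]$. Convexity follows.

Each odd part has on average at least $n\beta/L\ge2/\omega$ marked elements. By the Chernoff bound, with the stated probability each has at least $1/\omega$. Choosing this many from every odd part gives a set of size $b$ with $o=\mathbf 1$. For this set, (5.2) yields $H\le1-(1-\alpha)/(1+4\alpha)\le5\alpha$. Thus $\mathrm{OPT}\ge(1-\alpha)^2-5\alpha\ge1-7\alpha$. ∎

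### 5.3 One part per round

For $0\le t\le r+1$, let
$$c_t(S):=\frac{\omega\,\#\bigl(S\setminus(X_1\cup\dots\cup X_t)\bigr)}{L-t-1/2}.$$
This is a convex combination of $m_{t+1},\dots,m_L$. Let $\ell^{(t)}$ be the loads obtained by replacing all of these with $c_t$. They have the same sum as $\ell$. The surrogate function
$$f_t(S):=Q(0)-Q(\ell^{(t)})$$
depends on the instance only through $X_1,\dots,X_t$.

For $0\le t\le r$, we call $S$ *$t$-typical* if
$$\begin{aligned}|m_j-c_t|&\le\rho\max\{1,c_t/M\}&&\text{for all }j>t,\text{ and}\\o_j&\le\alpha\max\{1,m_j/(2M)\}&&\text{for all odd }j.\end{aligned}\tag{5.3}$$

**Lemma 5.3.** *Let $0\le t\le r$ and $\Xi:=\rho^2/(2\omega LM)$.*

1. *A set $S$ determined by $X_1,\dots,X_t$ is $t$-typical with probability at least $1-3Le^{-\Xi}$.*
2. *If $S$ is $t$-typical, then $f(S)=Q(0)-Q(\ell)=f_{t+1}(S)$.*

*Proof.* (1) Condition on $X_1,\dots,X_t$, and let $\nu:=\max\{1,c_t/M\}$. For $j>t$, the variable $m_j$ has mean $c_t$. It is a sum of at most $LM\nu/\omega$ independent terms in $[0,2\omega]$. By Hoeffding's inequality, it deviates by more than $\rho\nu$ with probability at most $2e^{-\Xi}$.

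Next condition on the whole partition. For odd $j$, let $\nu':=\max\{1,m_j/(2M)\}$. The variable $o_j$ has mean $\beta m_j\le\alpha\nu'/2$. It is a sum of at most $2M\nu'/\omega$ independent terms in $[0,\omega]$. Hence it exceeds $\alpha\nu'$ with probability at most $\exp(-\alpha^2/(4\omega M))\le e^{-\Xi}$. A union bound gives the claim.

(2) Take an odd $j$. If $m_j\le2M$, then $o_j=o_{j+1}\le\alpha$. Otherwise $a_j,a_{j+1}\ge m_j-o_j\ge M$. So for each $i$, either $a_i+Z_i(o_i)=\ell_i$, or both of these numbers are at least $M$. Consequently $H(a,o)=Q(\ell)$.

The vectors $\ell$ and $\ell^{(t+1)}$ have the same sum and the same first $t+1$ entries. Each of their other entries is a sum of two numbers from the convex hull of $m_{t+1},\dots,m_L$. If $c_t\le M$, these entries lie in $[2c_t-2\rho,2c_t+2\rho]$, and Lemma 5.1(3) applies. If $c_t>M$, they are all at least $M$. In both cases $Q(\ell)=Q(\ell^{(t+1)})$. ∎

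**Lemma 5.4.** *If $S$ is $r$-typical and $\#S\le b$, then*
$$f(S)\le1-\frac1e-\frac1{75L^2}+4\alpha.$$

*Proof.* The budget gives $\sum_j\ell_j\le L$ and $c_r\le1\le M$. Thus $|m_{r+1}-m_{r+2}|\le2\rho$ by (5.3).

Put $\eta_j:=m_j-1/2$, so that $\eta_0=-1/2$ and $\ell_j-1=\eta_{j-1}+\eta_j$. Then
$$|\eta_{j-1}|\le|\ell_j-1|+|\eta_j|\quad\text{and}\quad2|\eta_{r+1}|\le|\ell_{r+2}-1|+2\rho.$$
Chaining these inequalities gives $\sum_j|\ell_j-1|\ge1/2-\rho\ge1/3$.

The numbers $\chi_j:=\min\{|\ell_j-1|,1\}$ therefore also sum to at least $1/3$. By the Cauchy–Schwarz inequality, $\sum_j\chi_j^2\ge1/(9L)$. Since $e^{-s}\ge1-s+\frac13\min\{|s|,1\}^2$ for all real $s$,
$$\frac1L\sum_je^{-\ell_j}\ge\frac1e\Bigl(1+\frac1{27L^2}\Bigr)\ge\frac1e+\frac1{75L^2}.$$
We finish with (5.2), $Q(0)\le1$, and Lemma 5.3(2). ∎

*Proof of Theorem 1.1(b).* Fix the random choices of the algorithm. Consider the *surrogate run*, in which we answer round $t$ with $f_t$. By induction, its queries in round $t+1$ are determined by $X_1,\dots,X_t$, and its output is determined by $X_1,\dots,X_r$.

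For $r\le n^{1/12}$,
$$\Xi=\Omega\Bigl(\frac n{L^{10}\log^2L}\Bigr)=\Omega\Bigl(\frac{n^{1/6}}{\log^2n}\Bigr),\qquad\frac1{4\omega}\ge\Xi.$$
We apply Lemmas 5.2 and 5.3(1), with a union bound over the at most $\exp(n^{1/7})$ queries and the output. For large $n$, the following hold together with probability at least $1-\alpha$:

- $\mathrm{OPT}\ge1-7\alpha$.
- For each $t<r$, all queries in round $t+1$ of the surrogate run are $t$-typical.
- The output $S$ of the surrogate run is $r$-typical.

On this event, Lemma 5.3(2) shows that all the surrogate answers are values of $f$. The true run therefore coincides with the surrogate run. By Lemma 5.4,
$$\frac{f(S)}{\mathrm{OPT}}\le f(S)+7\alpha\le1-\frac1e-\frac1{75L^2}+11\alpha.$$

Off the event, the ratio is at most one. Its expectation is thus at most
$$1-\frac1e-\frac1{75L^2}+12\alpha\le1-\frac1e-\frac1{100L^2}.$$
Averaging over the random choices of the algorithm, we find a fixed instance on which the expected ratio obeys the same bound. Finally, $100L^2=400(r+2)^2$. ∎

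## 6 Conclusion

Tracking the greedy process with predicted proximal steps makes the error quadratic in the frame length, without any Lipschitz bound on the marginal gains. The lower bound shows that no algorithm can improve this order. The exponent of $1/\varepsilon$ in the adaptive complexity of (1.1) is therefore $1/2$.

A factor $\log^{3/2}n$ still separates our bounds, and for $r=o(\log^2n)$ the lower bound of [15] remains the stronger one. We have not optimised the range $\varepsilon\ge n^{-1/6}$ or the number of queries. For general matroid constraints the lower bound continues to hold, but our algorithm relies on a single price, and we do not know the optimal exponent.

## Appendix A. An antitone gradient estimate

*Proof of Lemma 4.2.* We draw once, for $i\in E$ and $m=1,\dots,J$, independent exponential variables $\tau_i^m$ of rate $b$. Let $R_m(x):=\{i\mid\tau^m_i\le x_i\}$, which is distributed as $R(x)$. Define
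$$\tilde w_i(x):=\frac bJ\sum_{m=1}^J\bigl[f(R_m(x)\cup\{i\})-f(R_m(x))\bigr],\qquad w:=\tilde w+\frac\delta2\mathbf 1.$$
Then $w$ is antitone and right-continuous on rays, and $w_i(x)=\delta/2$ once $x_i\ge\max_m\tau^m_i$. On a ray, each $R_m$ takes at most $n+1$ values, which we know without queries. One round of $J(n+1)^2$ queries therefore determines the step function $w$ on the ray.

For accuracy, let $G:=\lceil4bn/\delta\rceil$. Consider the grid of $x\in[0,\infty]^E$ for which every $1-e^{-bx_i}$ is a multiple of $1/G$. We extend $\nabla F$ to this grid by (4.1). The marginal gains lie in $[0,1]$. Hence, by Hoeffding's inequality, $\|\tilde w-\nabla F\|_\infty\le\delta/4$ on the whole grid, except with probability
$$2n(G+1)^n\exp\bigl(-J\delta^2/(8b^2)\bigr).$$
A polynomially large $J$ makes this at most $\varepsilon/3$.

Any $x$ lies between grid points $x^-\le x\le x^+$ for which $R_m(x^-)\ne R_m(x^+)$ has probability at most $n/G$. By (4.1), $\|\nabla F(x^-)-\nabla F(x^+)\|_\infty\le bn/G\le\delta/4$. As $\tilde w$ and $\nabla F$ are antitone, $\|\tilde w(x)-\nabla F(x)\|_\infty\le\delta/2$. This gives item 5 for all $x$ simultaneously. ∎
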